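\documentclass[a4paper,oneside,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[text={16.5cm,24.5cm},centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Thr}{\mathsf{E}}
\newcommand{\tH}{\widetilde H}
\newcommand{\Was}{\mathcal{W}_2}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\newtheorem{hpth}{Hypothesis}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\title{Annealing diffusions in a spin glass potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the annealing diffusion $dX_t=\sqrt{\sigma(t)}\,dB_t-\frac12\nabla V(X_t)dt$ in $\R^N$, for large $N$, when $V(x)=\sum_i v(x_i)-H(x)$ and $H$ is a mixed $p$-spin Hamiltonian. We construct a one-site potential $v$, a decreasing schedule $\sigma$ and a time $T$, independent of $N$ and of the disorder, such that the signs of $X_T$ come arbitrarily close to the algorithmic threshold of $H$ on $\{-1,1\}^N$. In particular, with a suitable one-site potential, simulated annealing finds near ground states of the Sherrington--Kirkpatrick model in a time that does not grow with the dimension. The proof uses the dissipation of the free energy, a penalty that turns bad traps into saddles, and a rapidly oscillating potential whose effective shape is selected by the temperature.
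\end{abstract}

\section*{Introduction}

Simulated annealing \cite{KGV83} looks for the minimum of a function $V$ by adding noise to a gradient descent, and lowering this noise over time. Its continuous version on $\R^N$ is the \emph{annealing diffusion}
\begin{equation}\label{eq=sde}
 dX_t=\sqrt{\sigma(t)}\,dB_t-\tfrac12\nabla V(X_t)\,dt ,
\end{equation}
where the temperature $\sigma$ is a non-increasing function of time.

The classical theory fixes $V$ and lets $t$ go to infinity. For $\sigma(t)=c/\ln t$, the process concentrates on the global minima as soon as $c$ exceeds the height of the largest barrier \cite{CHS87,HKS89,Mic92}. Zitt \cite{Zit06} proved that the same schedule works for slowly growing potentials, and the growth conditions were weakened further in \cite{FT21,FMT21}.

In high dimension the barriers are often of order $N$, and this schedule then needs an exponential time to reach a temperature of order one. In practice one cools much faster, and expects the process to end in a trap. Zitt asks whether this trap is a good approximation of the global minimum, and points out that an answer will require a more specific potential \cite[section 1.4]{Zit06}. We consider the question for spin glasses, which were one of the original inspirations for the algorithm.

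\bigskip

Let $\xi(q)=\sum_{p=2}^P\xi_pq^p$ be a non-zero polynomial with non-negative coefficients. The \emph{mixed $p$-spin Hamiltonian} is
\[
 H(x)=\sum_{p=2}^P \sqrt{\xi_p}\,N^{-(p-1)/2}\sum_{i_1,\dots,i_p}J^{(p)}_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
\]
where the $J^{(p)}_{i_1\dots i_p}$ (the \emph{disorder}) are independent standard Gaussian variables. Its covariance is $N\xi(\langle x,y\rangle/N)$. The problem is to maximize $H$ on $\{-1,1\}^N$. The Sherrington--Kirkpatrick (SK) model is the case $\xi(q)=q^2/2$; it does have barriers of order $N$ \cite{Sel25}. The level to aim for is the following one.

\begin{dfn}\label{dfn=threshold}
The \emph{algorithmic threshold} is
\[
 \Thr=\sup\int_0^1\sqrt{\xi''(t)}\;\E[\alpha_t]\,dt .
\]
The supremum is over real Brownian motions $W$ and progressively measurable processes $\alpha$ such that $\E[\alpha_t^2]=1$ for almost every $t$, and $|\int_0^1\alpha_t\,dW_t|\le1$ almost surely.
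\end{dfn}

This is the value reached by the message passing algorithms of Montanari \cite{Mon19} and of El Alaoui, Montanari and Sellke \cite{AMS21}. The next statement gathers what we need from \cite[sections 2 and 4]{AMS21} and from \cite[theorem 1.3]{Che26}, which builds on \cite{Lop26}. It serves only to interpret $\Thr$.

\begin{thm}[El Alaoui--Montanari--Sellke; Chen]\label{thm=known}
If the extended Parisi functional of \cite{AMS21} attains its infimum, this infimum equals $\Thr$. If the usual zero-temperature Parisi functional has a strictly increasing minimizer, then $\Thr$ is the limit of $N^{-1}\max_{\{-1,1\}^N}H$. The latter condition holds for the SK model.
\end{thm}

For even $\xi$, no algorithm that is Lipschitz in the disorder can exceed the infimum of the extended functional \cite{HS25}.

The known algorithms that reach $\Thr$ are not physical dynamics. They keep a memory of their past, or follow eigenvectors of a Hessian, as in \cite{JSS24} for the SK model. Physicists predict that relaxation reaches the equilibrium energy of the SK model \cite{CK94}, but the guarantees we know for annealing in polynomial time concern high temperatures \cite{HMRW25,DHMR26,HLY26}. At low temperature, the energy reached by Langevin dynamics was found by Sellke \cite{Sel23} for pure spherical models.

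To run a diffusion one replaces the spins by real variables, each confined by a one-site potential $v$. This is the soft spin model of \cite{SZ82,BG97}. We write $q(x)=|x|^2/N$, and we cut $H$ off far from the cube by setting
\[
 \tH(x)=H\big(\rho(q(x))\,x\big).
\]
Here $\rho$ is a fixed smooth function with values in $(0,1]$, equal to $1$ on $[0,2]$ and to $q^{-1/2}$ on $[3,\infty)$. All diffusions in $\R^N$ start from the law $\mathcal N(0,\sigma(0)\mathrm{Id})$. The starting point, the Brownian motion and the disorder are independent. ``With high probability'' means with probability tending to $1$ as $N\to\infty$. We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives. Signs are taken coordinatewise, with $\sign 0=1$.

Here is our main result.

\begin{thm}\label{thm=main}
Let $\eps>0$. There exist a function $v(y)=y^2+w(y)$ with $w\in C_b^\infty(\R)$, a time $T$, and a positive non-increasing step function $\sigma$ on $[0,T]$, all depending only on $\xi$ and $\eps$, with the following property. With high probability, the annealing diffusion \eqref{eq=sde} in the potential
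\[
 V(x)=\sum_{i=1}^Nv(x_i)-\tH(x)
\]
stays in the ball $\{q<2\}$ up to time $T$, and
\[
 H(\sign X_T)\ge(\Thr-\eps)N .
\]
\end{thm}

The process never sees the cut-off, so the result also holds with $H$ in place of $\tH$. For the SK model, theorem \ref{thm=known} shows that $\sign X_T$ is a near ground state. The potential is fixed, and the temperature is the only quantity that changes with time. The function $v$, however, is built for the purpose and oscillates rapidly. We do not treat the quartic double well, nor Glauber dynamics on $\{-1,1\}^N$.

If the sum $\sum_iv(x_i)$ is replaced by a more general symmetric penalty, no oscillation is needed and the schedule hardly matters. This is our second result, and a step towards the first.

\begin{thm}\label{thm=penalty}
Let $\eps>0$. There exist constants $\sigma_0,\Sigma_0>0$ and smooth symmetric functions $U_N:\R^N\to\R$, independent of the disorder, with the following property. Fix a positive non-increasing $C^1$ schedule with $\sigma(0)\le\sigma_0$, and a time $T$ such that $\Sigma=\int_0^T\sigma\ge\Sigma_0$. With high probability, the annealing diffusion in $V=U_N-\tH$ satisfies
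\[
 \frac1\Sigma\int_0^T\sigma(t)\,H(\sign X_t)\,dt\ge(\Thr-\eps)N .
\]
\end{thm}

One may for instance cool as fast as $\sigma_0/(1+t)$.

Several ideas in the proof come from earlier work. We follow the free energy of the process, as in \cite{Mic92,Zit06}, and use small dissipation as a substitute for equilibrium, as in \cite{LMRRW24}. That a diffusion quickly leaves saddles of extensive index was shown by another method in \cite{Sel23}, on the sphere and at fixed temperature. Uniform Hessian bounds were introduced in this subject by Subag \cite{Sub21}, and adapted to the SK model in \cite{JSS24}. Our penalty plays the role of the generalized TAP correction of \cite{CPS23}. Finally, it is known that a rough potential slows a diffusion down and produces an effective potential that depends on the temperature \cite{Zwa88,DP16}. We prescribe this dependence, and control the error uniformly in $N$.

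Section \ref{sec=main} gives the main line of the proof. The one-site potential is built in section \ref{sec=comb} and the penalty in section \ref{sec=penalty}. Section \ref{sec=spectral} proves the spectral estimate on which the penalty relies. The annexes contain an approximation of the control $\alpha$, a law of large numbers, and regularity estimates on the density.

\section{The main line of the proof}\label{sec=main}

Constants $C,c$ never depend on $N$. We write $\|\cdot\|$ for the norm of a matrix or tensor as a multilinear form, $\mu_x=N^{-1}\sum_i\delta_{x_i}$ for the empirical law of $x\in\R^N$, and $\Was$ for the quadratic Wasserstein distance. Probability measures on $\R$ have a finite second moment, and $\mu(f)=\int f\,d\mu$.

\subsection{Dissipation of the free energy, and saddles}

In this subsection $V$ is deterministic, and satisfies two hypotheses with a constant $L\ge1$.

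\begin{hpth}[Growth]\label{h=growth}
$V(0)\le LN$, and $V(x)\ge|x|^2/L-LN$ for all $x$.
\end{hpth}

\begin{hpth}[Regularity]\label{h=reg}
$V$ is smooth, and each of its derivatives of order at least two is bounded. Moreover $\|\nabla^2V\|\le L$, and $|\nabla\tr(M\nabla^2V)|\le L\sqrt N\|M\|$ for every constant matrix $M$.
\end{hpth}

We call $x$ a \emph{$c$-saddle} if $\nabla^2V(x)$ has at least $cN$ eigenvalues in $(-\infty,-c]$. Nothing is required of the gradient.

\begin{prop}\label{prop=free}
Let $\sigma$ be positive, non-increasing and $C^1$, with $\sigma(0)\le1/2$. There is a $C=C(L)$ such that, for all $t$,
\begin{equation}\label{eq=energy}
 \E V(X_t)\le V(0)+C\sqrt{\sigma(0)}\,N .
\end{equation}
For all $c,\delta>0$ there is a $C'=C'(L,c,\delta)$ such that, whenever $\Sigma=\int_0^T\sigma\ge1$,
\begin{equation}\label{eq=saddle}
 \frac1\Sigma\int_0^T\sigma(t)\,\PP(X_t\text{ is a $c$-saddle})\,dt\le\delta+C'\big(\sqrt{\sigma(0)}+\Sigma^{-1/2}\big).
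\end{equation}
\end{prop}

\begin{proof}
The differentiations and integrations by parts below are justified in annex \ref{sec=density}. Let $p_t$ be the density of $X_t$ and $r_t=\nabla V+\sigma(t)\nabla\log p_t$, so that $\partial_tp_t=\frac12\dv(p_tr_t)$. Let $I_t\ge0$ be the relative entropy of $p_t$ with respect to the fixed probability density $e^{-V}/Z$. By hypothesis \ref{h=growth}, $\log Z\le CN$. We use the free energy
\[
 \mathcal F_t=\E V(X_t)+\frac{\sigma}{1-\sigma}I_t
 =\frac1{1-\sigma}\Big(\E V(X_t)+\sigma\int p_t\log p_t+\sigma\log Z\Big).
\]
With $R_t^2=N^{-1}\E|r_t(X_t)|^2$, its derivative is
\[
 \frac{d\mathcal F_t}{dt}=-\frac{NR_t^2}{2(1-\sigma)}+\frac{\sigma'}{(1-\sigma)^2}I_t\le-\frac N2R_t^2 .
\]
Since $X_0$ is a centered Gaussian vector, $\E V(X_0)\le V(0)+L\sigma(0)N$ and $I_0\le CN(1+|\log\sigma(0)|)$. Now \eqref{eq=energy} follows from $\E V(X_t)\le\mathcal F_t\le\mathcal F_0$. As $\mathcal F_t\ge-LN$, we also get
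\begin{equation}\label{eq=dissipation}
 \int_0^\infty R_t^2\,dt\le C .
\end{equation}

For a smooth vector field $z$ of polynomial growth, together with its derivatives, an integration by parts gives
\begin{equation}\label{eq=stein}
 \E\big[\langle z,\nabla V\rangle-\sigma\dv z\big](X_t)=\E\langle z,r_t\rangle(X_t).
\end{equation}
Put $n_t^2=N^{-1}\E|\nabla V(X_t)|^2$. The choice $z=\nabla V$ gives $n_t^2\le n_tR_t+L\sigma$, hence $n_t\le R_t+\sqrt{L\sigma}$.

By the Weierstrass theorem there is a polynomial $\psi$ such that, on $[-L,L]$,
\[
 \psi\ge0,\qquad -\lambda\psi(\lambda)\ge c^{-1}\ind{\lambda\le-c}-\delta .
\]
Let $S=\nabla^2V$ and $A=\psi(S)$. The vector $\dv(S^k)$, with coordinates $\sum_j\partial_j(S^k)_{ij}$, is the sum over $l+m=k-1$ of the vectors $S^l\,\nabla\tr(M\nabla^2V)$, where $M$ is frozen at the value $S^m$. Hypothesis \ref{h=reg} therefore gives $|\dv A|\le C'\sqrt N$.

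We apply \eqref{eq=stein} to $z=A\nabla V$. Here $\langle z,\nabla V\rangle\ge0$ and $\dv z=\tr(AS)+\langle\dv A,\nabla V\rangle$, so that
\[
 \sigma\big(\PP(X_t\text{ is a $c$-saddle})-\delta\big)\le-\frac\sigma N\,\E\tr(AS)
 \le C'(n_tR_t+\sigma n_t)\le C'\big(R_t^2+\sqrt\sigma R_t+\sigma^{3/2}\big).
\]
By \eqref{eq=dissipation} and the Cauchy--Schwarz inequality, the right hand side has an integral over $[0,T]$ of at most $C'(1+\sqrt\Sigma+\sqrt{\sigma(0)}\,\Sigma)$.
\end{proof}

\subsection{A landscape without bad traps, and deterministic limits}

By a standard net argument, with high probability $\|J^{(p)}\|\le C\sqrt N$ for all $p\le P$. We call this event $\Omega_N$. In the variable $x/\sqrt N$, the polynomial $H/N$ then has coefficient tensors of bounded norm, and the cut-off map has bounded range and bounded derivatives. Hence there is an $L_0=L_0(\xi)$ such that, on $\Omega_N$,
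\begin{equation}\label{eq=smooth}
 \|\nabla^k\tH(x)\|\le L_0N^{1-k/2}\qquad(x\in\R^N,\ 0\le k\le3).
\end{equation}
To measure the quality of a point we use
\[
 G(x)=\tH(x)-L_0\sqrt N\,|x-\sign x| .
\]
On $\Omega_N$, this function is $2L_0\sqrt N$-Lipschitz and $G(x)\le H(\sign x)$. We also fix a double well $g(y)=(y^2-1)^2/(1+y^2)$. It satisfies $g-y^2\in C_b^\infty$, and
\[
 (|y|-1)^2\le g(y)\le2(|y|-1)^2 .
\]
The following result is proved in section \ref{sec=penalty}.

\begin{thm}\label{thm=landscape}
Let $\eta>0$. There are deterministic smooth symmetric functions $U_N$, and constants $K\ge20(L_0+1)$ and $L,C,c>0$, such that:
\begin{enumerate}
\item $U_N(x)=K\sum_ig(x_i)$ when $q(x)\ge3/2$, and $\|\nabla^2U_N\|\le C$ everywhere.
\item $\partial_iU_N(x)=u(\mu_x,x_i)$, where $u$ does not depend on $N$, is smooth in its second variable, and satisfies
\begin{equation}\label{eq=u}
 |u(\mu,0)|+|\partial_yu(\mu,y)|\le C,\qquad |u(\mu,y)-u(\mu',y)|\le C(1+|y|)\Was(\mu,\mu').
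\end{equation}
\end{enumerate}
Moreover, on an event $\Omega_N'\subset\Omega_N$ of high probability that depends only on the disorder, $V=U_N-\tH$ satisfies hypotheses \ref{h=growth} and \ref{h=reg}, and:
\begin{enumerate}
\setcounter{enumi}{2}
\item $V(0)\le(-\Thr+3\eta)N$.
\item Every $x$ either is a $c$-saddle with $q(x)\le3/2$, or satisfies $G(x)\ge-V(x)-2\eta N$.
\end{enumerate}
\end{thm}

Thus a point that lies below the origin and is not a saddle rounds to a good configuration. We also need a law of large numbers, proved in annex \ref{sec=lln}.

\begin{lmm}\label{lmm=lln}
Let $\sigma$ be bounded and measurable, and let $X$ solve, on $[0,T]$,
\[
 dX_{t,i}=\sqrt{\sigma(t)}\,dB_{t,i}+\tfrac12\big(\partial_i\tH(X_t)-u_t(\mu_{X_t},X_{t,i})\big)dt .
\]
Suppose that $u_t$ is piecewise constant in $t$, smooth in $y$, and satisfies \eqref{eq=u}. Suppose also that the map $x\mapsto(u_t(\mu_x,x_i))_i$ is Lipschitz, uniformly in $N$. Then, for each $t$, the number $\tH(X_t)/N$ and the empirical laws of $X_t$ and of $\nabla\tH(X_t)$ converge in probability to deterministic limits. The laws converge for $\Was$.
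\end{lmm}

For all these processes, Gronwall's lemma shows that on $\Omega_N$ the moments of $\sup_{t\le T}q(X_t)$ are bounded, and that $\E|X_t-X_s|^2\le CN|t-s|$. We use these bounds freely.

\subsection{Annealing with the penalty}\label{sec=proofPenalty}

We prove theorem \ref{thm=penalty}. We may suppose $\eps<1$. Take $\eta=\eps/10$ in theorem \ref{thm=landscape}, and fix a disorder in $\Omega_N'$. On $\{q\le3/2\}$ we have $|G|+|V|\le CN$, so that, for all $x$,
\[
 G(x)\ge-V(x)-2\eta N-CN\,\ind{x\text{ is a $c$-saddle}} .
\]
Apply proposition \ref{prop=free} with $\delta=\eta/(2C)$. If $\sigma_0$ is small and $\Sigma_0$ is large, it gives
\begin{equation}\label{eq=mean}
 \E V(X_t)\le(-\Thr+4\eta)N,\qquad\frac1\Sigma\int_0^T\sigma(t)\,\E G(X_t)\,dt\ge(\Thr-7\eta)N .
\end{equation}
By lemma \ref{lmm=lln}, $\mu_{X_t}$ converges to a deterministic law $\nu_t$, and $G(X_t)/N$ to a number $e(t)$. By the moment bounds, the latter convergence holds in $L^1([0,T]\times\Omega_N')$. Therefore
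\begin{equation}\label{eq=e}
 \frac1{N\Sigma}\int_0^T\sigma(t)G(X_t)\,dt\longrightarrow\frac1\Sigma\int_0^T\sigma(t)e(t)\,dt\ge\Thr-7\eta
\end{equation}
in probability. Since $G(x)\le H(\sign x)$, theorem \ref{thm=penalty} follows.

We record one more fact:
\begin{equation}\label{eq=radius}
 \nu_t(y^2)\le3/2\quad\text{for all }t .
\end{equation}
Indeed, if $q(x)\ge3/2$ then $V(x)\ge KN(\sqrt{3/2}-1)^2-L_0N\ge N$. If \eqref{eq=radius} failed, we would have $V(X_t)\ge N$ with high probability. Since $V\ge-LN$, this would contradict \eqref{eq=mean}.

\subsection{From the penalty to a one-site potential}

From now on $X$ is the process of the last subsection, at the constant temperature $\sigma_0$. By \eqref{eq=e} we may fix a time $T_1>0$, independent of $N$, such that $e(T_1)\ge\Thr-7\eta$. We first replace the penalty by a succession of one-site potentials.

\begin{dfn}
A \emph{protocol} consists of times $0=t_0<\dots<t_n=T_1$, temperatures $\sigma_1>\dots>\sigma_n>0$, and smooth compactly supported functions $v_1,\dots,v_n$ on $\R$. Its process $\hat X$ starts from $\mathcal N(0,\sigma_1\mathrm{Id})$ and solves, on $[t_{k-1},t_k]$,
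\[
 d\hat X_t=\sqrt{\sigma_k}\,dB_t+\tfrac12F_k(\hat X_t)\,dt,\qquad F_k(x)_i=\partial_i\tH(x)-2x_i-v_k'(x_i).
\]
\end{dfn}

\begin{prop}\label{prop=protocol}
For every $\delta>0$ there is a protocol with $\sigma_1=\sigma_0$, independent of $N$, with the following property. If $\hat X$ and $X$ have the same starting point and Brownian motion, then with high probability $\sup_{t\le T_1}|\hat X_t-X_t|\le\delta\sqrt N$.
\end{prop}

\begin{proof}
Let $\zeta$ be smooth, compactly supported and equal to $1$ on $[-1,1]$. For $R\ge1$, set
\[
 v_k(y)=\zeta(y/R)\int_0^y\big(u(\nu_{t_k},z)-2z\big)dz .
\]
By \eqref{eq=u}, $|v_k''|$ is bounded independently of $R$ and of the subdivision. So is the Lipschitz constant of $F_k$ on $\Omega_N$. If $\hat\sigma(t)$ is the temperature of the protocol, Gronwall's lemma gives
\[
 \sup_{t\le T_1}|\hat X_t-X_t|\le C\sum_k\int_{t_{k-1}}^{t_k}|F_k(X_t)+\nabla V(X_t)|\,dt+C\sup_{t\le T_1}\Big|\int_0^t(\sqrt{\hat\sigma}-\sqrt{\sigma_0})\,dB\Big| .
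\]
By Doob's inequality in each coordinate and the law of large numbers, the last term is at most $C(\sqrt{\sigma_1}-\sqrt{\sigma_n})\sqrt N$ with high probability.

The $i$-th coordinate of $F_k(x)+\nabla V(x)$ is at most $C(1+|x_i|)(\Was(\mu_x,\nu_{t_k})+\ind{|x_i|\ge R})$ in absolute value. As $N\to\infty$, the integrand divided by $\sqrt N$ is thus asymptotically at most
\[
 C\Was(\nu_t,\nu_{t_k})+C\,\nu_t\big((1+y^2)\ind{|y|\ge R}\big)^{1/2}.
\]
The path $t\mapsto\nu_t$ is continuous for $\Was$, so its range is compact. Both terms are therefore uniformly small if the subdivision is fine and $R$ is large. It remains to take the $\sigma_k$ close enough to $\sigma_0$.
\end{proof}

Next, any protocol can be imitated by cooling in a single potential. This is the object of section \ref{sec=comb}.

\begin{thm}\label{thm=comb}
Fix a protocol and $\delta>0$. There exist $w\in C_b^\infty(\R)$, a time $T$, a positive non-increasing step schedule, and an increasing bijection $\vartheta:[0,T]\to[0,T_1]$, all independent of $N$, with the following property. The annealing diffusion $Z$ in the potential $\sum_i(x_i^2+w(x_i))-\tH(x)$ can be coupled with $\hat X$, for the same disorder, so that
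\[
 \limsup_{N\to\infty}\ \sup_{t\le T}\ N^{-1}\,\E\big[|Z_t-\hat X_{\vartheta(t)}|^2\ind{\Omega_N}\big]\le\delta^2 .
\]
\end{thm}

\begin{proof}[Proof of theorem \ref{thm=main}]
Apply proposition \ref{prop=protocol}, then theorem \ref{thm=comb}, and glue the two couplings. For each $t$ and large $N$, we have $|Z_t-X_{\vartheta(t)}|\le3\delta\sqrt N$ with probability at least $1/2$. By lemma \ref{lmm=lln}, $G(Z_T)/N$ and $|Z_t|/\sqrt N$ converge in probability to constants. The first constant is therefore at least $\Thr-7\eta-6L_0\delta$. By \eqref{eq=radius}, the second one is at most $\sqrt{3/2}+3\delta$. For small $\delta$, this gives $H(\sign Z_T)\ge(\Thr-\eps)N$ with high probability.

With high probability the drift of $Z$ is $O(\sqrt N)$ throughout $[0,T]$. Apply the law of large numbers to the moduli of continuity of the coordinates of the noise. It shows that, for some $h>0$, with high probability $|Z_t-Z_s|\le\delta\sqrt N$ whenever $|t-s|\le h$. Using the bound on $|Z_t|$ at finitely many times, we get $\sup_t|Z_t|\le(\sqrt{3/2}+5\delta)\sqrt N<\sqrt{2N}$.
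\end{proof}

\subsection{Comments}

Proposition \ref{prop=protocol} shows that $\Thr$ is also reached by deforming a one-site potential at an essentially constant temperature. Analog Ising machines work on this principle, with quartic potentials (see \cite{YMG23}).

The proof gives no reasonable bound on $T$ in terms of $\eps$, and $w$ varies on a very small scale. Theorem \ref{thm=main} describes what annealing is able to do, rather than a practical recipe. It would be interesting to know whether a simple double well is enough for the SK model. Our argument does not decide this.

\section{The one-site potential}\label{sec=comb}

We prove theorem \ref{thm=comb}. The protocol is fixed, and $\beta_k=1/\sigma_k$. The function $w$ will oscillate on a small scale $\ell$. In this section, constants may depend on the protocol, but not on $\ell$.

\subsection{One potential, several effective shapes}

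In dimension one, a diffusion at inverse temperature $\beta$ sees a potential $w$ through its scale and speed densities $e^{\beta w}$ and $e^{-\beta w}$. We prescribe their local averages at all the $\beta_k$ simultaneously.

\begin{lmm}\label{lmm=comb}
There are constants $\kappa_1,\dots,\kappa_n>0$ with the following property. For each $\ell\in(0,1)$ there is a $w\in C_b^\infty(\R)$, with $|w|\le C$, such that the functions $\omega_k=w-v_k$ satisfy, for both signs,
\begin{equation}\label{eq=average}
 \Big|\int_0^y\big(e^{\pm\beta_k\omega_k(z)}-\kappa_k\big)dz\Big|\le C\ell(1+|y|)\qquad(y\in\R,\ 1\le k\le n).
\end{equation}
\end{lmm}

\begin{proof}
Let $\Gamma=\{0,\pm\beta_1,\dots,\pm\beta_n\}$. Define $f:\R\to\R^\Gamma$ by $f_0=1$ and $f_{\pm\beta_k}=e^{\pm\beta_kv_k}$. Its coordinates lie between two positive constants. The matrix $Q=(e^{-\Lambda(\gamma-\gamma')^2})_{\gamma,\gamma'\in\Gamma}$ tends to the identity as $\Lambda\to\infty$. We fix $\Lambda$ so large that $Q^{-1}f(y)$ has positive coordinates for all $y$, and we set $\pi_\gamma(y)=e^{-\Lambda\gamma^2}(Q^{-1}f(y))_\gamma$. Then
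\begin{equation}\label{eq=moments}
 \sum_{\gamma'\in\Gamma}\pi_{\gamma'}(y)\,e^{2\Lambda\gamma\gamma'}=e^{\Lambda\gamma^2}f_\gamma(y)\qquad(\gamma\in\Gamma).
\end{equation}
For $\gamma=0$, this says that $\pi(y)$ is a probability vector.

Cut each cell $[j\ell,(j+1)\ell)$ into intervals of lengths $\ell\pi_\gamma(j\ell)$, $\gamma\in\Gamma$. Consider the step function equal to $2\Lambda\gamma$ on the interval labelled $\gamma$, and let $w$ be its convolution with a mollifier of width $\ell^2$. In each cell, the convolution changes the function on a set of length $O(\ell^2)$, and $v_k$ varies by $O(\ell)$. By \eqref{eq=moments}, the mean of $e^{\pm\beta_k\omega_k}$ on each cell is $\kappa_k+O(\ell)$, with $\kappa_k=e^{\Lambda\beta_k^2}$. Summing over the cells gives \eqref{eq=average}.
\end{proof}

The graph of $w$ is a comb, whose teeth have $2n+1$ different heights. Each time the temperature is lowered, a rarer and deeper family of wells takes over, together with a rarer and higher family of barriers. The widths of the $k$-th families encode $v_k$.

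The schedule has $n$ stages. Stage $k$ has temperature $\sigma_k$ and lasts $\kappa_k^2(t_k-t_{k-1})$. We call $T$ the total duration, and $\vartheta$ the continuous function that starts from $0$ and has slope $\kappa_k^{-2}$ during stage $k$. None of these depends on $\ell$. During stage $k$, the annealing diffusion solves
\[
 dZ_{t,i}=\sqrt{\sigma_k}\,dB_{t,i}-\tfrac12\omega_k'(Z_{t,i})\,dt+\tfrac12F_k(Z_t)_i\,dt .
\]
In the rest of the section, all expectations are restricted to $\Omega_N$.

\subsection{Averaging the oscillations}

Let $\mathcal L_k=\frac{\sigma_k}2\partial^2-\frac12\omega_k'\partial$, and let $s_k(y)=\kappa_k^{-1}\int_0^ye^{\beta_k\omega_k}$. Then $\mathcal L_ks_k=0$ and $1/C\le s_k'\le C$. By \eqref{eq=average}, $|s_k(y)-y|\le C\ell(1+|y|)$. It\^o's formula gives, during stage $k$,
\begin{equation}\label{eq=scale}
 d\,s_k(Z_{t,i})=s_k'(Z_{t,i})\Big(\sqrt{\sigma_k}\,dB_{t,i}+\tfrac12F_k(Z_t)_i\,dt\Big).
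\end{equation}
Since $|F_k(x)|\le C(\sqrt N+|x|)$, Gronwall's lemma shows that $\E|Z_t|^2\le CN$ on $[0,T]$, uniformly in $\ell$.

\begin{lmm}\label{lmm=corrector}
Let $\varphi$ be $s_k'$ or $(s_k')^2$. For all $t\le t'$ in stage $k$,
\[
 \frac1N\sum_i\E\Big|\int_t^{t'}\big(\varphi(Z_{r,i})-\kappa_k^{-2}\big)dr\Big|\le C\ell .
\]
\end{lmm}

\begin{proof}
We drop the index $k$. Define $\Psi$ by $\Psi(0)=0$ and
\[
 \Psi'(y)=2\beta e^{\beta\omega(y)}\int_0^y(\varphi-\kappa^{-2})e^{-\beta\omega},
\]
so that $\mathcal L\Psi=\varphi-\kappa^{-2}$. The integrand is $\kappa^{-2}(\kappa-e^{-\beta\omega})$ in the first case, and $\kappa^{-2}(e^{\beta\omega}-e^{-\beta\omega})$ in the second. By \eqref{eq=average}, $|\Psi'(y)|\le C\ell(1+|y|)$ and $|\Psi(y)|\le C\ell(1+y^2)$. By It\^o's formula, the integral to be bounded equals
\[
 \Psi(Z_{t',i})-\Psi(Z_{t,i})-\int_t^{t'}\Psi'(Z_{r,i})\Big(\sqrt\sigma\,dB_{r,i}+\tfrac12F(Z_r)_i\,dr\Big).
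\]
We average over $i$, and conclude with the Cauchy--Schwarz inequality and the bound on $\E|Z_r|^2$.
\end{proof}

\subsection{The coupling}

From now on, a missing index $k$ refers to the current stage. Let $M_{t,i}=\int_0^ts'(Z_{r,i})\sqrt\sigma\,dB_{r,i}$, where the last stage is continued forever. These martingales are orthogonal, and their brackets go to infinity. We apply Knight's theorem \cite[chapter V, theorem 1.9]{RY99} conditionally on the disorder and on $Z_0$. It provides a standard Brownian motion $\hat B$ in $\R^N$, independent of these data, such that $M_{t,i}=\hat B_i(\langle M_i\rangle_t)$.

Set $A_t=\int_0^t\sigma\kappa^{-2}dr$, and define $\hat Z$ by
\[
 \hat Z_t=Z_0+\hat B(A_t)+\frac12\int_0^t\kappa^{-2}F(\hat Z_r)\,dr .
\]
Jointly with the disorder, $(\hat Z_t)$ has the law of $(\hat X_{\vartheta(t)})$. In particular, this law does not depend on $\ell$.

We sum \eqref{eq=scale} over the stages, and replace $s_k(y)$ by $y$ at their end points. This gives
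\[
 Z_{t,i}-\hat Z_{t,i}=\frac12\int_0^ts'(Z_{r,i})\big(F(Z_r)-F(\hat Z_r)\big)_i\,dr+\Delta^1_{t,i}+\Delta^2_{t,i}+\Delta^3_{t,i}.
\]
Here $\Delta^1$ is the error made in the replacement, so that $\E|\Delta_t^1|^2\le C\ell^2N$, and
\[
 \Delta^2_t=M_t-\hat B(A_t),\qquad\Delta^3_{t,i}=\frac12\int_0^t\big(s'(Z_{r,i})-\kappa^{-2}\big)F(\hat Z_r)_i\,dr .
\]
The bracket $\langle M_i\rangle_t$ is a bounded stopping time in the time-changed filtration of $\hat B_i$. Hence, by lemma \ref{lmm=corrector},
\[
 \E|\Delta_t^2|^2=\sum_i\E\big|\langle M_i\rangle_t-A_t\big|\le C\ell N .
\]

For $\Delta^3$, cut the stages into $O(1/h)$ blocks of length at most $h$, with left end points $r_j$. On each block we replace $F(\hat Z_r)_i$ by $F(\hat Z_{r_j})_i$, and then discard it if its absolute value exceeds $R$. What remains is bounded by $CR$, and lemma \ref{lmm=corrector} applies on each block. The three steps give
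\[
 \frac1N\,\E|\Delta_t^3|^2\le Ch+C\max_j\frac1N\sum_i\E\Big[F(\hat Z_{r_j})_i^2\,\ind{|F(\hat Z_{r_j})_i|>R}\Big]+\frac{CR^2\ell}h .
\]
By lemma \ref{lmm=lln}, the empirical laws of $\hat Z_{r_j}$ and $\nabla\tH(\hat Z_{r_j})$ converge for $\Was$. With the moment bounds, this shows that the middle term vanishes if we let $N$, then $R$, go to infinity. We choose $h$, then $R$, then $\ell$. In this way $\limsup_N\sup_tN^{-1}\E|\Delta^1_t+\Delta^2_t+\Delta^3_t|^2$ can be made as small as we wish.

Finally, $s'$ is bounded and $F$ is Lipschitz, uniformly in $\ell$ and $N$. Gronwall's lemma, applied to $\E|Z_t-\hat Z_t|^2$, ends the proof of theorem \ref{thm=comb}.

\section{The penalty}\label{sec=penalty}

We prove theorem \ref{thm=landscape}. Suppose that each coordinate $x_i$ is allowed to diffuse with a coefficient $a_i$, and that we may choose the correlations between coordinates. Section \ref{sec=spectral} shows, in spectral terms, that $H/N$ can then be made to grow at the rate $\sqrt{\xi''(q(x))}\,\langle a\rangle\langle a^2\rangle^{1/2}$, where $\langle\cdot\rangle$ is the average over $i$. This holds at every point $x$.

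We fix a good rule for choosing the $a_i$. Up to its sign, the penalty is the total gain that this rule promises from $x$ onwards. Following the rule then keeps $V$ constant, and a small tilt creates directions of descent.

\subsection{A control and its clock}

Let $K=\max(20(L_0+1),L_0^2/(4\eta))$. Given functions $a(t,y)=a_t(y)$ and $\varsigma(q)$, put
\[
 \mathcal R(t,\mu)=\varsigma\big(\mu(y^2)\big)\,\mu(a_t)\,\mu(a_t^2)^{1/2}.
\]
The following lemma is proved in annex \ref{sec=control}.

\begin{lmm}\label{lmm=control}
There exist $a\in C_b^\infty(\R^2)$, even in $y$ and with $\inf a>0$, and a smooth compactly supported $\varsigma$, with $0\le\varsigma\le\sqrt{\xi''}$ on $\R_+$, such that the solution of $dY_t=a_t(Y_t)dW_t$, $Y_0=0$, satisfies
\[
 \E Y_1^2\le3/2,\qquad K\,\E g(Y_1)\le\eta,\qquad\int_0^1\mathcal R(t,\mathrm{Law}(Y_t))\,dt\ge\Thr-\eta .
\]
\end{lmm}

Let $P_{t,s}$, for $-1\le t\le s\le1$, be the transition operators of this diffusion. We apply them to the functions $\psi\in\{y^2,g,a_s,a_s^2\}$. Since $a$ is in $C_b^\infty$ and is bounded below, standard parabolic regularity shows that $P_{t,s}\psi-\psi$ is bounded, with bounded derivatives of all orders in $(t,s,y)$. Moreover
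\begin{equation}\label{eq=backward}
 \big(\partial_t+\tfrac12a_t^2\partial_y^2\big)P_{t,s}\psi=0 .
\end{equation}

The penalty cannot depend on time, so we have to read the time from the configuration. Let $\phi_t=P_{t,1}(y^2)$. The function $\phi''$ solves $\partial_t\phi''+\frac12(a^2\phi'')''=0$, a linear equation with bounded coefficients, and it equals $2$ at time $1$. By the Feynman--Kac formula, $\phi_t''\ge c>0$. Thus $\phi_t$ is even and convex, and $\partial_t\phi_t\le-c$.

Put $q_*=\phi_0(0)=\E Y_1^2$. For every $\mu$ we have $\mu(\phi_0)\ge q_*$ and $\mu(\phi_1)=\mu(y^2)$. If $\mu(y^2)<q_*$, we define the \emph{clock} $\tau(\mu)$ as the unique $t\in[0,1)$ such that
\[
 \mu(\phi_t)=q_* .
\]
Otherwise we set $\tau(\mu)=1$. The clock is continuous, and $\tau(\delta_0)=0$.

\subsection{Definition of the penalty}

For $-1\le t\le1$, let
\[
 \theta(t,\mu)=K\mu(P_{t,1}g)-\int_t^1\mathcal R(s,\mu P_{t,s})\,ds+\eta(1-t).
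\]
There is a $C_1$ such that $|\partial_t\theta|\le C_1$ for all $t$ and $\mu$. Choose $h\in(0,1)$ with $C_1h\le\eta$. Let $\chi$ be smooth and non-decreasing, with $\chi(t)=t$ for $t\le1-h$ and $\chi(t)=1$ for $t\ge1-h/2$. Writing $\tau(x)$ for $\tau(\mu_x)$, we define
\[
 U_N(x)=N\,\theta\big(\chi(\tau(x)),\mu_x\big).
\]
On the open set $\{\tau<1\}=\{q<q_*\}$, this function is smooth by the implicit function theorem. On the open set $\{\tau>1-h/2\}$, which contains $\{q\ge q_*\}$, it equals $K\sum_ig(x_i)$. So $U_N$ is smooth everywhere, and the first part of point 1 holds. Point 3 follows from lemma \ref{lmm=control}, since $V(0)=N\theta(0,\delta_0)$.

By the chain rule, $N\partial_i\theta(t,\mu_x)=u_0(t,\mu_x,x_i)$. Here $u_0(t,\mu,\cdot)$ is $K(P_{t,1}g)'$ plus an integral over $s$ of the functions $(P_{t,s}\psi)'$, with coefficients that are bounded Lipschitz functions of the averages $\mu(P_{t,s}\psi)$. Hence $\partial_iU_N(x)=u(\mu_x,x_i)$, with
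\[
 u(\mu,y)=u_0(\chi(\tau),\mu,y)-\chi'(\tau)\,\partial_t\theta(\chi(\tau),\mu)\,\frac{\phi_\tau'(y)}{\mu(\partial_t\phi_\tau)},\qquad\tau=\tau(\mu).
\]
On $\{\mu(y^2)\le4\}$, the averages and the clock are Lipschitz for $\Was$. On $\{\mu(y^2)\ge3/2\}$ we have $u=Kg'$. This gives \eqref{eq=u}, hence point 2.

\subsection{Estimates on the derivatives}

We say that a smooth function $f$ on $\{q<q_*\}$ is \emph{tame} if, uniformly in $N$,
\[
 |f|\le C,\qquad|\nabla f|\le CN^{-1/2},\qquad\|\nabla^2f\|\le C/N,\qquad|\nabla\tr(M\nabla^2f)|\le CN^{-1/2}\|M\|,
\]
and if the off-diagonal part of $\nabla^2f$ has trace norm at most $C/N$. Recall that the diagonal part of a matrix has a smaller trace norm than the matrix itself. We also introduce the generator of $N$ independent copies of $Y$:
\[
 \mathcal A_tf=\frac12\sum_ia_t(x_i)^2\,\partial_i^2f .
\]

\begin{lmm}\label{lmm=tame}
The function $U_N/N$ is tame. If $t=\tau(x)<1-h$, then
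\begin{equation}\label{eq=hjb}
 \mathcal A_t(U_N/N)(x)=\mathcal R(t,\mu_x)-\eta+O(1/N).
\end{equation}
\end{lmm}

\begin{proof}
If $\psi''$ and $\psi'''$ are bounded, then $x\mapsto\mu_x(\psi)$ is tame. Indeed, its Hessian is diagonal, and the vector in the fourth bound has coordinates $M_{ii}\psi'''(x_i)/N$. This applies to the averages $\mu_x(P_{t,s}\psi)$ and to their derivatives in $t$ and $s$.

We now use two forms of the chain rule, where dots denote derivatives in $t$:
\begin{align}
 \nabla^2\big[\Phi(f_1,\dots,f_m)\big]&=\sum_j\partial_j\Phi\,\nabla^2f_j+\sum_{j,l}\partial_{jl}\Phi\,\nabla f_j\otimes\nabla f_l,\label{eq=chain1}\\
 \nabla^2\big[f(\tau(x),x)\big]&=\nabla^2f+\dot f\,\nabla^2\tau+\nabla\dot f\otimes\nabla\tau+\nabla\tau\otimes\nabla\dot f+\ddot f\,\nabla\tau\otimes\nabla\tau.\label{eq=chain2}
\end{align}
Suppose that the functions $f_j$ and $\tau$ are tame, that $f$ and its time derivatives are tame, and that $\Phi$ has bounded derivatives. The terms containing $\otimes$ then have trace norm $O(1/N)$, and their pairing with $M$ has a gradient of norm $O(N^{-3/2}\|M\|)$. The pairing of a tame Hessian with $M$ is $O(\|M\|)$, so the pairing of the other terms has a gradient of norm $O(N^{-1/2}\|M\|)$. Both compositions are therefore tame.

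By \eqref{eq=chain1}, $\theta(t,\mu_x)$ and its time derivatives are tame. For the clock, take $f(t,x)=\mu_x(\phi_t)$. Then $f(\tau(x),x)$ is constant and $\dot f\le-c$. Thus $\nabla\tau=-\nabla f/\dot f$, and we may solve \eqref{eq=chain2} for $\nabla^2\tau$. The same estimates show that $\tau$ is tame. So are $\chi(\tau)$ and $U_N/N$.

In the computation of $\mathcal A_t$, the terms containing $\otimes$ contribute $O(1/N)$. By \eqref{eq=backward}, $\partial_t+\mathcal A_t$ annihilates every average $\mu_x(P_{t,s}\psi)$. Hence, at $t=\tau(x)$,
\[
 (\partial_t+\mathcal A_t)\theta=\mathcal R(t,\mu_x)-\eta+O(1/N),\qquad
 \mathcal A_t\tau=-\frac{\mathcal A_tf}{\dot f}+O(1/N)=1+O(1/N).
\]
Near a point where $\tau<1-h$ we have $\chi(\tau)=\tau$, and \eqref{eq=chain2} gives $\mathcal A_t(U_N/N)=\mathcal A_t\theta+\dot\theta\,\mathcal A_t\tau+O(1/N)$. This proves \eqref{eq=hjb}.
\end{proof}

The lemma, together with the explicit form of $U_N$ on $\{q\ge q_*\}$, completes point 1 and gives hypothesis \ref{h=reg} for $U_N$. For $\tH$, that hypothesis follows from \eqref{eq=smooth}: for a unit vector $z$,
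\[
 |\tr(M\nabla^3\tH[z])|\le N\|M\|\,L_0N^{-1/2}.
\]
The higher derivatives of $\tH$ are bounded because it is homogeneous of degree $0$ outside a ball. Hypothesis \ref{h=growth} follows from $|U_N-K\sum_ig(x_i)|\le C_1N$.

\subsection{Good points and saddles}

It remains to prove point 4. We distinguish two cases.

\paragraph{The clock has run out: $\tau(x)\ge1-h$.}
Let $d=|x-\sign x|$. By the choice of $h$ and $K$,
\[
 U_N(x)\ge K\sum_ig(x_i)-\eta N\ge Kd^2-\eta N\ge L_0\sqrt N\,d-2\eta N .
\]
This is the inequality $G(x)\ge-V(x)-2\eta N$.

\paragraph{The clock is running: $t=\tau(x)<1-h$.}
Here $q(x)<q_*\le3/2$, so that $\tH=H$ near $x$. Let $D_i=\partial_i^2U_N(x)$ and $a_i=a_t(x_i)$. By \eqref{eq=hjb},
\[
 \langle Da^2\rangle\le2\sqrt{\xi''(q(x))}\,\langle a\rangle\langle a^2\rangle^{1/2}-2\eta+O(1/N).
\]
Put $\delta=\eta/(3\sup a^2)$. For large $N$, the number $\lambda(x,D,a)$ defined in \eqref{eq=lambda} below is at most $-3\delta$. By theorem \ref{thm=spectral}, with high probability and for all such $x$ at once, $\diag(D)-\nabla^2H(x)$ has at least $cN$ eigenvalues in $(-\infty,-2\delta]$.

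To get $\nabla^2V(x)$ we add the off-diagonal part of $\nabla^2U_N(x)$. It has bounded trace norm, hence at most $C/\delta$ eigenvalues above $\delta$. By Weyl's inequalities, $\nabla^2V(x)$ has at least $cN-C/\delta$ eigenvalues in $(-\infty,-\delta]$. After decreasing $c$, the point $x$ is a $c$-saddle. Theorem \ref{thm=landscape} is proved.

\section{A uniform bound on the spectrum of the Hessian}\label{sec=spectral}

For $x,D\in\R^N$ and $a\in(0,\infty)^N$, let
\begin{equation}\label{eq=lambda}
 \lambda(x,D,a)=\frac{\langle Da^2\rangle-2\sqrt{\xi''(q(x))}\,\langle a\rangle\langle a^2\rangle^{1/2}}{\langle a^2\rangle}.
\end{equation}

\begin{thm}\label{thm=spectral}
For all $A\ge1$ and $\delta>0$ there is a $c>0$ such that the following holds with high probability. For all $x$ with $q(x)\le2$, all $D\in[-A,A]^N$ and all $a\in[1/A,A]^N$, the matrix $\diag(D)-\nabla^2H(x)$ has at least $cN$ eigenvalues smaller than $\lambda(x,D,a)+\delta$.
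\end{thm}

The case $D=0$, $a=1$ is essentially in \cite{Sub21}, and related estimates for the SK model are in \cite{JSS24}.

\subsection{The edge of the limiting spectrum}

Let $\Xi$ be a GOE matrix whose off-diagonal entries have variance $1/N$. We use Pastur's theorem \cite{Pas72}. Suppose that the entries of a deterministic $D^N\in\R^N$ are uniformly bounded, that their empirical law converges to the law of a variable $D$, and that $s_N\to s\ge0$. Then the spectral measure of $\diag(D^N)-\sqrt{s_N}\,\Xi$ converges in probability to a compactly supported law $\varrho$. Its Stieltjes transform $m(z)=\int(y-z)^{-1}\varrho(dy)$ satisfies
\begin{equation}\label{eq=pastur}
 m(z)=\E\,\frac1{D-\omega(z)},\qquad\omega(z)=z+s\,m(z),\qquad\operatorname{Im}z>0 .
\end{equation}

\begin{lmm}\label{lmm=edge}
Let $a$ be a bounded positive variable, defined on the same space as $D$. The left end $z_*$ of the support of $\varrho$ satisfies
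\[
 z_*\,\E[a^2]\le\E[Da^2]-2\sqrt s\;\E[a]\,\E[a^2]^{1/2}.
\]
\end{lmm}

\begin{proof}
On $(-\infty,z_*)$ we have $m>0$ and $\omega'\ge1$, and $\omega$ goes to $-\infty$ at $-\infty$. Let $d_*$ be the left end of the support of $D$. Suppose that $\omega(z_0)=d_*$ for some $z_0<z_*$. Then $\omega$ has an analytic inverse near $d_*$, which preserves the real line and the upper half-plane. By \eqref{eq=pastur}, the Stieltjes transform of $D$ coincides there with $m\circ\omega^{-1}$, so it has continuous real boundary values near $d_*$. By Stieltjes inversion, $D$ has no mass near $d_*$, which is absurd.

Thus, for $z<z_*$, the variable $b=D-\omega(z)$ is bounded below by a positive number, and $\E[1/b]=m(z)$ by continuity. The Cauchy--Schwarz inequality gives
\[
 \E[(D-z)a^2]=\E[ba^2]+s\,m(z)\,\E[a^2]\ge\frac{\E[a]^2}{m(z)}+s\,m(z)\,\E[a^2]\ge2\sqrt s\;\E[a]\,\E[a^2]^{1/2}.
\]
We conclude by letting $z$ increase to $z_*$.
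\end{proof}

\subsection{From one point to all points}

\begin{proof}[Proof of theorem \ref{thm=spectral}]
Let $f(y)=\min(1,\max(-y,0))$, and
\[
 I(x,D,a)=N^{-1}\tr f\big(\diag(D)-\nabla^2H(x)-(\lambda(x,D,a)+\delta)\mathrm{Id}\big).
\]
It is enough to bound $I$ from below by a positive constant, uniformly.

Fix $(x,D,a)$. Differentiating the covariance of $H$ shows that the restrictions to $x^\perp$ of the quadratic forms $\nabla^2H(x)$ and $\sqrt{\xi''(q(x))}\,\Xi$ have the same law. The two matrices can thus be coupled so that their difference has rank at most $2$. Let $I'$ be obtained from $I$ by replacing the first matrix with the second. As $f$ is monotone with values in $[0,1]$, interlacing gives $|I-I'|\le2/N$.

There is a $c>0$ such that $\E I'\ge4c$ for all large $N$ and all $(x,D,a)$. Otherwise we could find a sequence along which $\E I'\to0$, and along which $q(x)$ and the empirical law of the pairs $(D_i,a_i)$ converge. Then $\lambda(x,D,a)$ converges to some $\lambda$, and $\lambda\ge z_*$ by lemma \ref{lmm=edge}. Pastur's theorem gives $\E I'\to\int f(y-\lambda-\delta)\varrho(dy)>0$, a contradiction.

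By the Hoffman--Wielandt inequality, $I'$ is a $C/N$-Lipschitz function of the standard Gaussian variables that define $\Xi$. Gaussian concentration yields, for large $N$,
\[
 \PP\big(I(x,D,a)<2c\big)\le e^{-c'N^2}.
\]
On $\Omega_N$, by \eqref{eq=smooth}, $I$ has a modulus of continuity independent of $N$ for the distance
\[
 N^{-1/2}|x-x'|+\max_i|D_i-D_i'|+\max_i|a_i-a_i'| .
\]
At any fixed precision, the parameter set has a net of size $e^{CN}$ for this distance. A union bound over such a net shows that, with high probability, $I\ge c$ everywhere.
\end{proof}

\appendix

\section{Smoothing the control}\label{sec=control}

We prove lemma \ref{lmm=control}. Take $(\alpha,W)$ as in definition \ref{dfn=threshold}, with value at least $\Thr-\eta/2$, and let $M_t=\int_0^t\alpha\,dW$. Since $\E M_1^2=1$ and $|M_1|\le1$, we have $M_1=\pm1$. Replacing $dW$ by $\sign(\alpha)dW$, we may suppose $\alpha\ge0$. Multiplying $W$ by an independent symmetric sign, we may suppose that $(\alpha,W)$ and $(\alpha,-W)$ have the same law.

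\paragraph{A bounded control.}
For $\delta>0$, let $\tilde M$ be the martingale $\int\alpha_t\ind{t\ge\delta,\,\alpha_t\le1/\delta}\,dW_t$, stopped when it reaches $\pm2$, and let $\tilde\alpha$ be its integrand. Let $\hat M=\tilde M+\delta W'$, where $W'$ is an independent Brownian motion. Its diffusion coefficient is $\hat\alpha=(\tilde\alpha^2+\delta^2)^{1/2}$.

Since $|M|\le1$, Doob's inequality shows that the probability of stopping vanishes as $\delta\to0$. So $\tilde\alpha$ and $\hat\alpha$ converge to $\alpha$ in $L^2(dt\otimes d\PP)$. Consequently $\E\hat M_t^2\to t$ uniformly, $\E g(\hat M_1)\to0$, and
\[
 \int_0^1\sqrt{\xi''(\E\hat M_t^2)}\;\E[\hat\alpha_t]\,\E[\hat\alpha_t^2]^{1/2}dt\longrightarrow\int_0^1\sqrt{\xi''(t)}\;\E[\alpha_t]\,dt .
\]

\paragraph{A Markov control.}
Let $b(t,y)^2=\E[\hat\alpha_t^2\,|\,\hat M_t=y]$, with $b>0$. For $t<\delta$ we have $b=\delta$. For $t\ge\delta$,
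\[
 b(t,y)^2=\delta^2+\frac{\E\big[\tilde\alpha_t^2\exp\big((2y\tilde M_t-\tilde M_t^2)/(2\delta^2t)\big)\big]}{\E\big[\exp\big((2y\tilde M_t-\tilde M_t^2)/(2\delta^2t)\big)\big]}.
\]
Since $\tilde\alpha$ and $\tilde M$ are bounded, $b$ and all its derivatives in $y$ are bounded. Moreover $b\ge\delta$, and $b$ is even in $y$. The coefficient $\hat\alpha$ is bounded above and below, so Gy\"ongy's theorem \cite{Gyo86} applies: the solution of $dY=b(t,Y)dW$, $Y_0=0$, has the same one-dimensional marginals as $\hat M$. Hence $\E\,b(t,Y_t)^2=\E\hat\alpha_t^2$, and $\E\,b(t,Y_t)\ge\E\hat\alpha_t$ by Jensen's inequality. For small $\delta$, the three inequalities of the lemma thus hold strictly, with $b$ in place of $a$ and $\sqrt{\xi''}$ in place of $\varsigma$.

\paragraph{A smooth control.}
Extend $b$ by $\delta$ outside $t\in[0,1]$, and mollify it in $t$. The resulting functions $a$ are in $C_b^\infty$, even in $y$, at least $\delta$, uniformly bounded and uniformly Lipschitz in $y$. For almost every $t$ they converge to $b(t,\cdot)$ pointwise. By Gronwall's lemma, the corresponding diffusions converge in $L^2$, uniformly on $[0,1]$. The strict inequalities therefore persist for one of them. They also persist if $\varsigma$ is close enough to $\sqrt{\xi''}$, uniformly on $[0,2]$.

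\section{A law of large numbers}\label{sec=lln}

We deduce lemma \ref{lmm=lln} from state evolution \cite[proposition 3.1]{AMS21}, which reads as follows. Let $z^0\in\R^N$ have i.i.d.\ coordinates with a finite second moment, independent of the disorder. Let $f_k:\R^{k+1}\to\R$ be Lipschitz functions, applied coordinatewise, and $f_{-1}=0$. There are explicit numbers $d_{k,j}$, depending only on $\xi$, on the law of $z^0_1$ and on $f_0,\dots,f_k$, such that the iterates
\[
 z^{k+1}=\nabla H\big(f_k(z^0,\dots,z^k)\big)-\sum_{j=0}^kd_{k,j}\,f_{j-1}(z^0,\dots,z^{j-1})
\]
have the following property. For each $k$, the joint empirical law of $(z^0,\dots,z^k)$ converges in probability, for $\Was$, to a deterministic law.

Call a finite family of vectors \emph{elementary} if it is built from finitely many independent standard Gaussian vectors, independent of the disorder, by a fixed sequence of operations of two kinds. The first is to apply a smooth Lipschitz function coordinatewise to earlier vectors. The second is to apply $\nabla H$.

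The joint empirical law of an elementary family converges in the same sense. To see this, first round the Gaussian inputs to finitely many values. They can then be encoded in a single finitely valued $z^0$, of which they are smooth Lipschitz functions. By induction, each vector of the family is a smooth Lipschitz function of $(z^0,\dots,z^k)$ for an iteration of the above form: indeed, $\nabla H(f_k)$ is $z^{k+1}$ plus a fixed combination of the earlier $f_j$. State evolution therefore applies. On $\Omega_N$, both operations are Lipschitz on every ball $\{q\le C\}$, uniformly in $N$, so we may let the rounding error go to zero.

Now consider the Euler scheme of mesh $h$ for the equation of the lemma, on a grid that contains $t$ and the switching times. With $\rho=\rho(q(x))$ and $\rho'=\rho'(q(x))$,
\[
 \nabla\tH(x)=\rho\,\nabla H(\rho x)+2\rho'\,\frac{\langle x,\nabla H(\rho x)\rangle}N\,x .
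\]
By induction on the number of steps, the iterates $x$ and the vectors $\nabla\tH(x)$ are within $o(\sqrt N)$, in probability, of an elementary family. Indeed, the scalars in this formula and the law $\mu_x$ then have deterministic limits. By \eqref{eq=u}, replacing them by these limits changes the next iterate by $o(\sqrt N)$. Moreover $H(y)=\int_0^1\langle y,\nabla H(ry)\rangle\,dr$. The integrand is a polynomial in $r$, so the integral equals a finite quadrature sum, and $\tH(x)/N$ converges too.

The lemma thus holds for the Euler scheme. On $\Omega_N$ the drift is Lipschitz, so the scheme is within $C\sqrt{hN}$ of $X_t$ in $L^2$. The three quantities of the lemma are Lipschitz functions of $x/\sqrt N$. Their limits therefore form a Cauchy family as $h\to0$, and the lemma follows.

\section{Regularity of the density}\label{sec=density}

We justify the computations in proposition \ref{prop=free}. Here $N$ and a time horizon are fixed, and constants may depend on both. The Feynman--Kac formula for the forward equation gives
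\[
 p_t(x)=\E\Big[p_0(Y_t^x)\exp\Big(\frac12\int_0^t\Delta V(Y_s^x)\,ds\Big)\Big],\qquad dY_s^x=\sqrt{\sigma(t-s)}\,dB_s+\tfrac12\nabla V(Y_s^x)\,ds,\quad Y_0^x=x .
\]
The noise is additive and $\nabla V$ has bounded derivatives. Hence $x\mapsto Y_s^x$ is bi-Lipschitz and has bounded derivatives, with deterministic bounds. Moreover $Y_t^0$ has Gaussian tails, and $p_0$ is Gaussian.

It follows that $p_t(x)\ge ce^{-C|x|^2}$, and that $p_t$ and its derivatives in $x$ are $O(e^{-c|x|^2})$. By the forward equation, so is $\partial_tp_t$. Differentiating under the expectation and using the Cauchy--Schwarz inequality, we also get
\[
 \frac{|\nabla p_t(x)|^2}{p_t(x)}\le C\,\E\big[(1+|Y_t^x|^2)\,p_0(Y_t^x)\big]\le Ce^{-c|x|^2}.
\]
So the entropy and the dissipation are finite, we may differentiate $\mathcal F_t$ under the integral sign, and the integrations by parts produce no boundary terms.

\tableofcontents

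\end{document}
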